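\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bG}{\bar\Gamma}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\wn}{\mathsf{n}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\labelenumi}{(\roman{enumi})}

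\begin{document}

\title{A Stable Hall Metal in Two-Dimensional Aperiodic Systems:\\
Quantum Diffusion and Half-Integer Conductivities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Disordered electrons in a plane with a magnetic field are expected to be localized except at isolated energies, so that the Hall conductivity is an integer at almost every Fermi level. We show that this picture fails for aperiodic media. From any two insulators with a common gap and Chern numbers $\nu_0\neq\nu_1$, we build a statistically homogeneous composite whose absolutely continuous spectrum covers the gap and survives every small finite-range perturbation. When each site carries an independent random potential with a density, the spectrum in the gap is purely absolutely continuous and the mean square displacement is asymptotically linear in time, with an explicit constant. As the relaxation time diverges, the Kubo conductivity, averaged over the Fermi level, converges to $\sigma_{11}=\sigma_{22}=\frac12|\nu_1-\nu_0|$ and $\sigma_{12}=\frac12(\nu_0+\nu_1)$ in units of $e^2/h$. The results apply to Delone patterns and, in particular, to an explicit ergodic magnetic Schr\"odinger operator on $\Z^2$.
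\end{abstract}

{\scriptsize\tableofcontents}

\section{Introduction}

The theory of the integer quantum Hall effect rests on an index theorem. If the Fermi level of a homogeneous planar system of independent electrons lies in a spectral gap or a mobility gap, then the Hall conductivity is an integer multiple of $e^2/h$. This was proved for disordered crystals by Bellissard, van Elst and Schulz-Baldes \cite{BES}. Bourne and Prodan \cite{BP} extended it to ergodic families of Delone patterns, which include quasi-crystals and amorphous solids, and asked whether such media have the same Hall phases as crystals.

The index theorem does not say how much of the energy axis the gaps occupy, nor what happens outside them. The scaling theory of localization \cite{AALR,Khm,CC} supplies an expected answer. In the presence of disorder, all states should be localized except at isolated critical energies. At those energies the motion should be diffusive, and self-duality arguments predict $\sigma_{11}=\frac12$ and $\sigma_{12}\in\Z+\frac12$ in units of $e^2/h$ \cite{KLZ,DR}. If this held for every ergodic medium with independent disorder, the index theorem would determine the Hall conductivity at almost every Fermi level.

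Only parts of this picture are theorems. A jump of the Chern number forces dynamical delocalization at some energy \cite{GKS,PRR}. For the Anderson model without magnetic field, recent preprints establish pure point spectrum on $\Z^2$ at every disorder \cite{OA2}, and an interval of absolutely continuous spectrum on $\Z^d$, $d\geq3$, at weak disorder \cite{OA3}. Extended states were known earlier on trees \cite{Klein}. Quantum diffusion is a separate problem \cite{Simon}. It has been proved up to long but finite times \cite{ESY,BDH}, and for potentials that fluctuate in time \cite{KS}. To our knowledge, the following questions have remained open for ergodic Hamiltonians with static, independent disorder on every site:
\begin{enumerate}
\item Can such a Hamiltonian have absolutely continuous spectrum in two dimensions?
\item Can it diffuse for all times, with a finite and non-zero direct conductivity?
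\item Must a Hall plateau that is stable under disorder lie at an integer?
\end{enumerate}

We answer the first two questions positively and the third negatively. Take two insulators with a common gap $\Delta$ and Chern numbers $\nu_0\neq\nu_1$. We place them on the two sides of a single random curve, which fills the plane with positive density and has an ergodic law. Theorem~\ref{thm:ac} shows that the absolutely continuous spectrum of the composite $H$ covers $\Delta$. Theorems~\ref{thm:diff} and \ref{thm:cond} give the diffusion constant and the conductivity tensor for arbitrary stationary disorder that keeps the gaps of the two insulators open. For independent disorder with a density, Theorem~\ref{thm:and} shows that the spectrum in $\Delta$ is purely absolutely continuous and that
\begin{equation}\label{eq:intro}
\lim_{t\to\infty}\frac{\mathsf M_\varphi(t)}{t}=\frac{|\nu_1-\nu_0|}{\pi}\int\varphi(E)^2\,dE,
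\qquad
\lim_{\eta\searrow0}\sigma(\eta)=\frac{e^2}{2h}
\begin{pmatrix}|\nu_1-\nu_0|&\nu_0+\nu_1\\-\nu_0-\nu_1&|\nu_1-\nu_0|\end{pmatrix}.
\end{equation}
Here $\mathsf M_\varphi(t)$ is the mean square displacement in a smooth energy window $\varphi$ inside $\Delta$, and $\sigma(\eta)$ is the Kubo conductivity at relaxation rate $\eta$, averaged over Fermi levels in $\Delta$ with any smooth weight. We use units with $e=\hbar=1$, so $e^2/h=1/2\pi$. Three conclusions follow:
\begin{enumerate}
\item Aperiodic media in the plane support a metallic phase which no small finite-range perturbation can localize.
\item For $\nu_0=0$ and $\nu_1=1$, this phase has $\sigma_{11}=\sigma_{12}=e^2/2h$ on a whole interval of energies. These are the values predicted for the critical point, and they do not depend on the strength of the disorder within the stated range.
\item There is an ergodic nearest-neighbour Anderson model on $\Z^2$ which is a diffusive metal at weak disorder and an insulator at strong disorder (Example~\ref{ex:harper}).
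\end{enumerate}

The construction combines two ideas. First, distant parts of the curve are kept apart by insulating corridors of growing width. The states in the gap then form a one-dimensional chiral wire, although they fill the plane. Corridors of this kind were used by H\"aggstr\"om and Mester \cite{HM} to make two percolating clusters coexist in the presence of noise. The quantized current of a single edge or interface, and the resulting absolutely continuous spectrum, are well known \cite{FGW,KRS,BW,BY}, also for curved geometries \cite{DZ,MS}. Theorem~\ref{thm:ac}, as a statement about one curve, is close to the results of Drouot and Zhu \cite{DZ}. What is new there is that it applies to a homogeneous bulk.

Second, at large scales our curve is a paperfolding curve \cite{DK}. Its steps form a Rudin--Shapiro sequence \cite{MFT}, so its increments have exactly the covariance of Brownian motion. Ballistic motion along the wire therefore becomes diffusion in the plane. To compute the conductivity, we identify the local Chern marker with the height function of the current in the wire, and we replace the position operators by coordinates that are smoothed along the wire.

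The medium is designed, and it has long-range order. Our results do not decide what happens for independent disorder on a periodic background, where we have no reason to doubt the scaling theory.

\section{Composite patterns}

\subsection{Definitions and stability}

A pattern is a countable set $\cL$ of orbitals. Each orbital has a position in $\R^2$, denoted by the same letter, and every unit square contains at most $N$ orbitals. This covers Delone sets with internal degrees of freedom. We work on $\ell^2(\cL)$, with basis $\delta_x$, and write $A(x,y)=\langle\delta_x,A\delta_y\rangle$. Functions on $\cL$, such as the coordinates $X_1,X_2$, act by multiplication. We put
\[
\partial_aA=i[A,a],\qquad A(t)=e^{itH}Ae^{-itH},\qquad \square=[0,1)^2 .
\]
A Hamiltonian is a self-adjoint operator $H$ with $\|H\|\leq M$ and $H(x,y)=0$ for $|x-y|>R$. The numbers $N,M,R$ are fixed but arbitrary.

Suppose that an open interval $\Delta$ is free of spectrum, and let $P$ be the spectral projection below $\Delta$. For $p\in\R^2$ let $\Lambda_j=\one(X_j>p_j)$. The Chern number is
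\begin{equation}\label{eq:chern}
2\pi i\,\Tr\big(P\big[[P,\Lambda_1],[P,\Lambda_2]\big]\big).
\end{equation}
It is an integer, independent of $p$, and constant along norm-continuous paths of Hamiltonians that keep the gap open \cite{ASS,EGS}. For ergodic families, averaging over $p$ gives the trace per volume formula of \cite{BES,BP}, up to the convention for the sign.

\begin{defn}\label{def:int}
An \emph{interface} is a polygonal curve $\Gamma:\R\to\R^2$, parametrized by arc length, such that
\begin{equation}\label{eq:sep}
|\Gamma(r)-\Gamma(r')|\geq c\min\big\{|r-r'|,\ |r-r'|^{1/32}\big\}
\end{equation}
for some $c>0$, and such that both components of its complement contain arbitrarily large discs. We call the left component $D_1$ and the right component $D_0$.
\end{defn}

\begin{defn}\label{def:comp}
Let $H_0,H_1$ be Hamiltonians on $\cL$ with a common gap $\Delta$ and Chern numbers $\nu_0,\nu_1$, and assume that $\nu=\nu_1-\nu_0\neq0$. A \emph{composite} is any Hamiltonian $H$ such that $H(x,y)=H_j(x,y)$ whenever $x\in D_j$ and $\dist(x,\Gamma)>R$.
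\end{defn}

\begin{remark}\label{rem:stab}
Nothing is assumed about $H$ within distance $R$ of $\Gamma$. If $V$ is self-adjoint, of finite range and $\|V\|<\frac12|\Delta|$, then $H+V$ is a composite of $H_0+V$ and $H_1+V$. The Chern numbers are unchanged, and $\Delta$ is shortened by $\|V\|$ at each end. In this sense all results below are stable. $\Diamond$
\end{remark}

\subsection{Random media and transport coefficients}

A random interface is a random oriented curve which almost surely satisfies Definition~\ref{def:int}, with non-random $c$. We parametrize it so that $\Gamma(0)$ is the first point of the curve closest to the origin, and we put
\[
\beta_t(r)=t^{-1/2}\big(\Gamma(tr)-\Gamma(0)\big).
\]
The rotation by $\pi/2$ is denoted by $J$.

\begin{defn}\label{def:med}
A random interface is a \emph{diffusive medium} if, for some $\alpha>0$:
\begin{itemize}
\item[\rm(M1)] Its law is invariant under $\Z^2$, and under $J$ combined with reversal of the orientation. The mean length of $\Gamma\cap\square$ is $1/\alpha$.
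\item[\rm(M2)] There are a constant $C$ and a random variable $Y\in L^4$ such that, for all $r,r'$,
\[
|\Gamma(r)-\Gamma(r')|\leq C|r-r'|^{1/2}+Y(1+|r|+|r'|)^{1/3}.
\]
\item[\rm(M3)] For all $r,r'\in\R$ and $j,k\in\{1,2\}$, the random variable $\beta_t^j(r)\beta_t^k(r')$ converges weakly in $L^2$, as $t\to\infty$, to the constant $\frac\alpha2\delta_{jk}(|r|+|r'|-|r-r'|)$.
\end{itemize}
\end{defn}

We construct an ergodic diffusive medium in Section~\ref{sec:fold}.

\begin{defn}\label{def:stat}
A \emph{stationary composite} is a random triple $(\cL,\Gamma,H)$, covariant under a measure-preserving action of $\Z^2$, in which $\Gamma$ is a diffusive medium and $H$ is almost surely a composite with non-random $N,M,R,\Delta,\nu_0,\nu_1$. Covariance of operators may be with respect to magnetic translations.

It is of \emph{Anderson type} if, in addition, the graph of non-zero off-diagonal entries of $H$ is almost surely connected and, given $\cL$, $\Gamma$ and these entries, the diagonal entries $V_x=H(x,x)$ are independent with absolutely continuous laws.
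\end{defn}

Bounded covariant operators carry the trace per volume and its norm,
\[
\cT(A)=\E\sum_{x\in\square}A(x,x),\qquad\|A\|_2^2=\cT(A^*A).
\]
We often use mass transport: for a covariant, absolutely summable function of two positions, the expected sum is the same whichever of the two positions is confined to $\square$.

For real $\varphi\in C_c^\infty(\Delta)$, the mean square displacement is
\begin{equation}\label{eq:msd}
\mathsf M_\varphi(t)=\E\sum_{x\in\square}\sum_y|y-x|^2\,\big|\langle\delta_y,e^{-itH}\varphi(H)\delta_x\rangle\big|^2 .
\end{equation}
A \emph{Fermi function} is a real smooth $f$ which equals $1$ below $\Delta$ and $0$ above $\Delta$, with $f'\in C_c^\infty(\Delta)$. The Kubo formula with relaxation rate $\eta>0$ is \cite{BES}
\begin{equation}\label{eq:kubo}
\sigma_{jk}(\eta)=-\int_0^\infty e^{-\eta t}\,\cT\big((\partial_{X_j}H)(t)\,\partial_{X_k}f(H)\big)\,dt .
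\end{equation}
This is the zero-temperature conductivity, averaged over the Fermi level with the weight $-f'$.

\begin{example}\label{ex:harper}
Let $H_{1/3}$ be the nearest-neighbour hopping operator on $\Z^2$ with flux $2\pi/3$ per plaquette. Its spectrum begins at $-1-\sqrt3$, and its lowest gap is $(-2,1-\sqrt3)$, with Chern number $\pm1$ \cite{TKNN}. Let the $\omega_x$ be independent and uniform on $[-1,1]$, let $\Gamma$ be an independent ergodic diffusive medium, and put
\[
H=H_{1/3}+2\cdot\one_{D_0}+\lambda\omega .
\]
For $0<\lambda<\frac12(3-\sqrt3)$, this is an ergodic composite of Anderson type, with $H_1=H_{1/3}+\lambda\omega$, $H_0=H_1+2$ and $\Delta=(-2+\lambda,1-\sqrt3-\lambda)$. Hence \eqref{eq:intro} holds with $\nu_0=0$ and $|\nu_1|=1$. For large $\lambda$, the whole spectrum is localized \cite{AM}. $\Diamond$
\end{example}

\begin{example}
Let $H_1$ be a covariant gapped Hamiltonian with non-zero Chern number over an ergodic family of Delone sets, as in \cite{BP}. Let $\Gamma$ be an independent diffusive medium. Then $H_1+2M\one_{D_0}$ is a stationary composite with $\nu_0=0$. $\Diamond$
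\end{example}

\section{The folded medium}\label{sec:fold}

A \emph{marked triangle} is an isosceles right triangle with a distinguished acute vertex $\mathsf A$, a second acute vertex $\mathsf B$ and the right angle at $\mathsf C$. Let $\mathsf O$ be the midpoint of $\mathsf{AB}$. The altitude $\mathsf{CO}$ cuts it into two marked triangles. The first half is $\mathsf{ACO}$, with $\mathsf A$ distinguished. The second half is $\mathsf{CBO}$, with $\mathsf C$ distinguished. A quarter turn about $\mathsf O$ carries the first half to the second.

Put $w_n=2^{n/32}$. We define marked triangles $T_0\subset T_1\subset\cdots$ with legs $L_n$, and arcs $\Gamma_n\subset T_n$ running from the distinguished vertex to the right angle.
\begin{itemize}
\item The triangle $T_0$ has legs of length $1$, and $\Gamma_0$ is a leg.
\item Move each side of $T_n$ outwards by $w_n$ to obtain $T_n^+$. Extend $\Gamma_n$ to an arc $\Gamma_n^+$ by two segments, the \emph{leads}, which join its endpoints to the corresponding vertices of $T_n^+$.
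\item Let $T_{n+1}$ be the marked triangle whose first half is $T_n^+$. Let $\Gamma_{n+1}$ be $\Gamma_n^+$, followed by its image under the quarter turn, run backwards.
\end{itemize}
We have $L_{n+1}=\sqrt2\,(L_n+(2+\sqrt2)w_n)$, and the lengths satisfy $|\Gamma_{n+1}|=2|\Gamma_n|+O(w_n)$. Thus $2^{-n/2}L_n$ increases to a limit $L_\infty$, with error $O(2^{-n/2}w_n)$, and $2^{-n}|\Gamma_n|$ also increases to a finite limit. We set
\[
\alpha=\lim_{n\to\infty}\frac{L_n^2}{2|\Gamma_n|}.
\]

We now place the origin at random. For $a\in\Z/4$, a tile of level $n$ and type $a$ is a translate of $J^a(T_n,\Gamma_n)$, with the arc run forwards if $a$ is even and backwards if $a$ is odd. A tile of level $n+1$ and type $a$ contains two tiles of level $n$, of types $a$ and $a\pm1$. The sign depends only on $n$.

Let $\Theta_n$ be the set of data $(a_n,z_n,b_n,b_{n+1},\dots)$. Here $a_n$ is the type of a tile of level $n$ containing the origin, $z_n\in J^{a_n}T_n$ is the position of the origin in it, and $b_k\in\{0,1\}$ says in which half of its parent the tile of level $k$ lies. We give $a_n$ and the $b_k$ independent uniform laws, and $z_n$ the Lebesgue measure multiplied by $2^{1-n}L_\infty^{-2}$. Passing to the parent embeds $\Theta_n$ in $\Theta_{n+1}$ and preserves the measure. Since $\Theta_n$ has mass $2^{-n}L_n^2/L_\infty^2$, the union $\Theta=\bigcup_n\Theta_n$ is a probability space. Each of its points determines an increasing sequence of tiles. We let $\Gamma$ be the union of their oriented arcs.

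\begin{prop}\label{prop:med}
The curve $\Gamma$ is a diffusive medium, and so is each of its dilates. All but countably many dilates are ergodic under $\Z^2$.
\end{prop}

The proof is given in the Appendix. Until then we use only Definitions~\ref{def:int} and \ref{def:med}.

\section{The algebra of the interface}

Let $H$ be a composite. For $z\in\Z^2$, let $d(z)=\dist(z,\Gamma)$, and let $s(z)$ be the smallest parameter at which this distance is attained. Extend $d$ and $s$ as constants on each square $z+\square$. In the random setting, $s=0$ on $\square$. Write
\[
\varrho(x,y)=1+|x-y|+d(x),\qquad \Pi_r=\one(s>r).
\]
By \eqref{eq:sep},
\begin{equation}\label{eq:s}
|x-\Gamma(s(x))|\leq d(x)+2,\qquad |s(x)-s(y)|\leq C\varrho(x,y)^{32}.
\end{equation}
Let $\cA$ be the $*$-algebra of operators with $|A(x,y)|\leq C_k(1+|x-y|)^{-k}$ for every $k$. Let $\cJ\subset\cA$ be the two-sided $*$-ideal defined by $|A(x,y)|\leq C_k\varrho(x,y)^{-k}$ for every $k$. In the random setting all constants are non-random.

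\begin{lemma}\label{lem:loc}
If $\varphi$ is smooth then $\varphi(H)\in\cA$, and if $\varphi\in C_c^\infty(\Delta)$ then $\varphi(H)\in\cJ$. If $A\in\cJ$ then $\partial_sA\in\cJ$, and the kernels of $[A,\Pi_r]$ and $(\Pi_r-\Pi_{r'})A$ are absolutely summable. In particular these two operators are trace class.
\end{lemma}

\begin{proof}
Let $\mathsf T_n$ be the $n$-th Chebyshev polynomial of $H/M$. It has norm at most $1$ and range $nR$, and its row at $x$ depends only on the rows of $H$ within distance $nR$ of $x$. The Chebyshev coefficients of $\varphi$ decay faster than any power. Hence $\varphi(H)\in\cA$, and for $x\in D_j$ the entries of $\varphi(H)-\varphi(H_j)$ in the row $x$ are $O((1+d(x))^{-k})$ for every $k$. If $\varphi\in C_c^\infty(\Delta)$, then $\varphi(H_j)=0$, so $\varphi(H)\in\cJ$.

The claim on $\partial_sA$ follows from \eqref{eq:s}. If $\Pi_r(x)\neq\Pi_r(y)$ or $\Pi_r(x)\neq\Pi_{r'}(x)$, then \eqref{eq:s} gives $|x-\Gamma(r)|\leq C\varrho(x,y)^{32}+|r-r'|$. So both kernels also decay rapidly in $|x-\Gamma(r)|$.
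\end{proof}

For a smooth symbol $g(E,E')$ with Chebyshev coefficients $g_{mn}$ on $[-M,M]^2$, we define
\[
g\bullet A=\sum_{m,n}g_{mn}\mathsf T_mA\mathsf T_n .
\]
This operation preserves $\cA$ and $\cJ$, and it is multiplicative in $g$. Moving it from one factor to the other under a trace exchanges $E$ and $E'$. The commutator $i[H,\cdot\,]$ has symbol $i(E-E')$. If $|a(x)-a(y)|\leq C(1+|x-y|)$, then
\begin{equation}\label{eq:dd}
\partial_af(H)=f^{[1]}\bullet\partial_aH,\qquad f^{[1]}(E,E')=\frac{f(E)-f(E')}{E-E'}.
\end{equation}
All these identities hold for polynomials and extend by continuity. In the stationary case, the spectral theorem for left and right multiplication by $H$ gives $\|g\bullet A\|_2\leq\sup|g|\,\|A\|_2$.

Fix an open interval $\Delta'$ with closure in $\Delta$, large enough to contain the supports of the test functions under discussion. Choose real $\hat h,\chi\in C_c^\infty(\Delta)$ with $\hat h(E)=E$ on $\Delta'$ and $\chi=1$ on $\supp\hat h$. Put
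\[
h=\hat h(H)\in\cJ,\qquad U_t=e^{-ith}\in1+\cJ .
\]
Then $U_t$ agrees with $e^{-itH}$ at energies in $\Delta'$. Since $U_t-1=\chi(H)(U_t-1)\chi(H)$, the dynamics stays near the interface uniformly in time:
\begin{equation}\label{eq:conf}
\sup_t\big\|(1+d)^k(U_t-1)(1+d)^k\big\|<\infty\qquad\text{for every }k.
\end{equation}
The same holds for $U_tA$ in place of $U_t-1$, for any fixed $A\in\cJ$. For $a=s$, and for $a$ as in \eqref{eq:dd}, we have
\begin{equation}\label{eq:heis}
U_t^*[a,U_t]=\int_0^tU_{t'}^*(\partial_ah)U_{t'}\,dt' .
\end{equation}
By Fourier transform, this gives a chain rule. If $Z$ commutes with $h$ and $g$ is smooth, then $Z\,\partial_ag(h)$ and $Zg'(h)\partial_ah$ have the same trace. This holds for $\cT$ when the operators are covariant, and for $\Tr$ when $\partial_ah$ is trace class.

\section{The local index formula}

\subsection{The Chern marker as a height function}

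Fix a Fermi function $f$ and a real $\psi\in C_c^\infty(\Delta')$ equal to $1$ near $\supp f'$. We write $f,\psi$ also for $f(H),\psi(H)$. The symbol
\[
\rho(E,E')=\frac{f^{[1]}(E,E')\,\big(1-\psi(E)\psi(E')\big)}{i(E-E')}
\]
vanishes near the diagonal, so it is smooth. It is also antisymmetric. By \eqref{eq:dd},
\begin{equation}\label{eq:split}
\partial_bf=G_b+i[H,B_b],\qquad G_b=\psi(\partial_bf)\psi,\qquad B_b=\rho\bullet\partial_bH .
\end{equation}
If $g\psi=0$, the Leibniz rule gives $\psi\,\partial_bg(H)\,\psi=0$. Consequently
\begin{equation}\label{eq:Hh}
\psi(\partial_bH)\psi=\psi(\partial_bh)\psi,\qquad G_b=\psi\,\partial_bf(h)\,\psi .
\end{equation}
The last expression also defines $G_s\in\cJ$.

For $\ell\geq1$ we smooth the curve and define new coordinates $\Phi=(\Phi_1,\Phi_2)$:
\[
\bG(r)=\frac1\ell\int_{-\ell/2}^{\ell/2}\Gamma(r+r')\,dr',\qquad
\Phi(x)=\begin{cases}\bG(s(x)),&d(x)\leq\ell,\\ x,&d(x)>\ell.\end{cases}
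\]
They satisfy
\begin{equation}\label{eq:phi}
|\bG'|\leq1,\qquad|\bG''|\leq2/\ell,\qquad|\Phi(x)-x|\leq4\ell,\qquad|\Phi(x)-\bG(s(x))|\leq4d(x)^2/\ell .
\end{equation}
With $\Lambda_j^p=\one(\Phi_j>p_j)$, we define the local marker
\[
q(p)=\mathsf Q(\Lambda_1^p,\Lambda_2^p),\qquad\mathsf Q(a,b)=-\Tr\big((\partial_aH)B_b\big).
\]
In the Chebyshev expansion of $q(p)$, the term $(m,n)$ involves only sites within distance $C(\ell+m+n)$ of $p$. Thus $q$ is well defined and bounded. The form $\mathsf Q$ is antisymmetric because $\rho$ is.

For a path $c$, let $[c]$ be the vector measure given by its unit tangent times arc length. If $c$ is closed, its winding number $\wn_c$ satisfies $[c]=-J\nabla\wn_c$ in the sense of distributions, and $\int|\wn_c|\leq\operatorname{length}(c)^2$. Similarly, $[\Gamma]=-J\nabla\one_{D_1}$. There is a unique function $N_\ell$ with
\[
[\bG]=-J\nabla N_\ell,\qquad N_\ell=\one_{D_1}\ \text{ at distance greater than $\ell+1$ from $\Gamma$}.
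\]
To obtain it, add to $\one_{D_1}$ the winding numbers of the loops formed by $\bG|_{[k,k+1]}$, the reverse of $\Gamma|_{[k,k+1]}$ and two segments, for $k\in\Z$.

\begin{prop}\label{prop:height}
For every $r\in\R$ and every Borel set $S\subset\Delta'$,
\begin{equation}\label{eq:flux}
\Tr\big(\one_S(H)\,i[h,\Pi_r]\big)=\frac{\nu}{2\pi}|S| .
\end{equation}
Moreover, there are a kernel $F\in\cJ$, independent of $\ell$, and loops $c_{xy}$ such that, almost everywhere,
\begin{equation}\label{eq:height}
q=\frac{\nu_0+\nu N_\ell}{2\pi}-\sum_{x,y}F(x,y)\,\wn_{c_{xy}},\qquad
\operatorname{length}(c_{xy})\leq C\varrho(x,y)^{64}\Big(|\bG'(s(x))|+\frac1\ell\Big).
\end{equation}
\end{prop}

\begin{proof}
Define $F(x,y)=i\big((f\psi)(x,y)\psi(y,x)-\psi(x,y)(f\psi)(y,x)\big)$. This kernel is real and antisymmetric, and $\sum_yF(x,y)=0$ because $f\psi$ and $\psi$ commute. For bounded $b$,
\begin{equation}\label{eq:GF}
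G_b(x,x)=\sum_yF(x,y)\big(b(y)-b(x)\big).
\end{equation}
By \eqref{eq:Hh} and the chain rule,
\[
I:=\sum_{x,y}F(x,y)\big(\Pi_r(y)-\Pi_r(x)\big)=\Tr G_{\Pi_r}=\Tr\big(f'(H)\,i[h,\Pi_r]\big).
\]
This number is independent of $r$, since the rows and columns of $F$ sum to zero and $(\Pi_r-\Pi_{r'})F$ is summable.

Let $c^0_{xy}$ be the path from $\Phi(x)$ to $\Phi(y)$ that runs first vertically and then horizontally. We claim that
\begin{equation}\label{eq:grad}
J\nabla q=\sum_{x,y}F(x,y)[c^0_{xy}] .
\end{equation}
Take $p'=(p_1',p_2)$ with $p_1'>p_1$, and put $a=\Lambda_1^p-\Lambda_1^{p'}$ and $b=\Lambda_2^p$. Then $a$ is supported in a vertical strip, while $B_b$ decays away from a horizontal line, so the trace may be cycled. By \eqref{eq:split}, and because $\partial_bf$ has zero diagonal,
\begin{equation}\label{eq:stokes}
q(p)-q(p')=\mathsf Q(a,b)=\Tr\big(a\,i[H,B_b]\big)=-\Tr(aG_b).
\end{equation}
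By \eqref{eq:GF}, $\partial q/\partial p_1$ is therefore the vertical component of the right side of \eqref{eq:grad}. Now take $p'=(p_1,p_2')$ with $p_2'>p_2$, and put $a=\Lambda_1^p$ and $b=\Lambda_2^p-\Lambda_2^{p'}$. The antisymmetry of $\mathsf Q$ and of $F$ gives
\[
q(p)-q(p')=\Tr(bG_a)=\sum_{x,y}b(y)F(x,y)\big(a(y)-a(x)\big).
\]
So $-\partial q/\partial p_2$ is the horizontal component, and \eqref{eq:grad} follows.

Close $c^0_{xy}$ to a loop $c_{xy}$ by going straight to $\bG(s(y))$, then along $\bG$ to $\bG(s(x))$, and then straight to $\Phi(x)$. The length bound follows from \eqref{eq:s} and \eqref{eq:phi}. In particular, $c_{xy}$ stays within distance $4\ell+C\varrho(x,y)^{64}$ of $x$, so the sums below converge absolutely on bounded sets. The straight pieces cancel in the sum over $x,y$, because the rows and columns of $F$ sum to zero. The pieces along $\bG$ add up to $-I[\bG]$. Hence
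\[
J\nabla q=I[\bG]+\sum_{x,y}F(x,y)[c_{xy}],
\]
which says that $q+IN_\ell+\sum F(x,y)\wn_{c_{xy}}$ is constant.

We evaluate the constant on unit squares in $D_j$ whose distance from $\Gamma$ tends to infinity. There $N_\ell=j$, and the sum of winding numbers tends to zero in $L^1$ by the decay of $F$. By the locality of the Chebyshev expansion, $q(p)$ differs by $o(1)$ from the marker computed with $H_j$ and $X$ in place of $H$ and $\Phi$. For $H_j$ we have $\psi=0$ and $f=P$, so $i[H_j,B_b]=i[P,b]$. Also $B_b$ is off-diagonal with respect to $P$, since $\rho$ vanishes when $E,E'$ lie on the same side of $\supp f'$. Thus $B_b=[P,[P,B_b]]$, and the marker of $H_j$ is
\[
\Tr\big([P,[P,\Lambda_1]]\,i[P,\Lambda_2]\big)=i\Tr\big(P\big[[P,\Lambda_1],[P,\Lambda_2]\big]\big)=\frac{\nu_j}{2\pi}.
\]
The constant therefore equals both $\nu_0/2\pi$ and $\nu_1/2\pi+I$. This gives $I=-\nu/2\pi$ and \eqref{eq:height}.

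Finally, $\int f'=-1$, and the derivatives of Fermi functions span $C_c^\infty(\Delta')$. Both sides of \eqref{eq:flux} are finite measures in $S$, and they agree on these test functions.
\end{proof}

\subsection{Extended states and the mean marker}

We now state the first of our main results. It involves no probability.

\begin{thm}[Stable extended states]\label{thm:ac}
Let $H$ be a composite. For every Borel set $S\subset\Delta$ of positive Lebesgue measure, the absolutely continuous part of $\one_S(H)$ is non-zero. In particular, $\Delta$ is contained in the absolutely continuous spectrum.
\end{thm}

\begin{proof}
Choose $\Delta'$ with $|S\cap\Delta'|>0$. Remove from $S\cap\Delta'$ a null set that carries the singular spectrum. By \eqref{eq:flux}, the spectral projection of the remaining set is non-zero.
\end{proof}

From now on $H$ is a stationary composite. For functions $a,b$ with covariant increments, as in \eqref{eq:dd}, we define the antisymmetric form
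\[
Q(a,b)=-\cT\big((\partial_aH)B_b\big).
\]

\begin{cor}\label{cor:Q}
As $\ell\to\infty$, $\;Q(\Phi_1,\Phi_2)=(\nu_0+\nu_1)/4\pi+O(1/\ell)$.
\end{cor}

\begin{proof}
As kernels, $\partial_{\Phi_j}H=\int\partial_{\Lambda_j^p}H\,dp_j$. Mass transport then gives $Q(\Phi_1,\Phi_2)=\E\int_\square q$. Rotating $\Gamma$ by $J$ and reversing it replaces $N_\ell$ by $1-N_\ell\circ J^{-1}$. Hence (M1) gives $\E\int_\square N_\ell=\frac12$. By mass transport again, the winding numbers in \eqref{eq:height} contribute at most
\[
\E\sum_{x\in\square}\sum_y|F(x,y)|\operatorname{length}(c_{xy})^2\leq C\big(\E|\bG'(0)|^2+\ell^{-2}\big).
\]
This is $O(1/\ell)$ by (M2), because $\bG'(0)=(\Gamma(\ell/2)-\Gamma(-\ell/2))/\ell$.
\end{proof}

\section{The transport formulas}

\subsection{Motion along the interface}

\begin{lemma}\label{lem:v}
There is a bounded, self-adjoint, covariant operator $v$ such that, for each $k\in\R$,
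\[
Z_t(k):=U_t^*e^{iks/t}U_te^{-iks/t}\longrightarrow e^{ikv}\qquad\text{in $\|\cdot\|_2$, as }t\to\pm\infty .
\]
It commutes with the spectral projections of $H$ in $\Delta$. If $Z$ is bounded, covariant and commutes with $h$, then
\begin{equation}\label{eq:mt}
\cT(Zv)=\cT(Z\partial_sh)=\E\int\one_\square(\Gamma(r))\,\Tr\big(Z\,i[h,\Pi_r]\big)\,dr .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:heis}, $v_t=t^{-1}U_t^*[s,U_t]$ is a time average of the bounded operator $\partial_sh$. By the mean ergodic theorem it has a limit $v$ in $\|\cdot\|_2$, which is the same for both signs of $t$. If $A=\varphi(H)$ with $\varphi\in C_c^\infty(\Delta)$, then $t[A,v_t]=U_t^*[A,s]U_t-[A,s]$ stays bounded. Hence $[A,v]=0$.

The first equality in \eqref{eq:mt} follows from $\cT(Zv_t)=\cT(Z\partial_sh)$. The second follows by mass transport from the kernel identity $\partial_sh=\int i[h,\Pi_r]\,dr$.

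Finally,
\[
\frac{d}{dk}Z_t(k)=iZ_t(k)\,e^{iks/t}v_te^{-iks/t}.
\]
Conjugation by $e^{iks}$ is a strongly continuous group of isometries for $\|\cdot\|_2$. So $e^{iks/t}v_te^{-iks/t}\to v$, uniformly for bounded $k$. Integrating the derivative of $Z_t(k)e^{-ikv}$ gives the stated convergence.
\end{proof}

We define a positive measure $\fm$ on $\Delta'$ by
\[
\fm(S)=2\pi\alpha\,\cT\big(\one_S(H)\,|v|\big).
\]
By \eqref{eq:flux}, \eqref{eq:mt} and (M1),
\begin{equation}\label{eq:m}
2\pi\alpha\,\cT\big(\one_S(H)\,v\big)=\nu|S|,\qquad\text{so that}\qquad|\nu|\,|S|\leq\fm(S)<\infty .
\end{equation}
Theorem~\ref{thm:diff} below shows that $\fm$ does not depend on the choice of $h$. It is therefore a locally finite measure on all of $\Delta$.

The next lemma says that the distance travelled along the curve becomes uncorrelated with the large-scale shape of the curve. For covariant $A,B\in\C+\cJ$ and $t\geq1$, define a random complex measure on $\R$ by
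\[
\int g\,d\mu_t=\sum_{x\in\square}\sum_y\overline{(U_tA)(y,x)}\;g\big(s(y)/t\big)\,(U_tB)(y,x).
\]
Recall that $s(x)=0$ here. The operators $[s,U_tA]$ and $[s,U_tB]$ have norm $O(t)$, so the Cauchy--Schwarz inequality gives the non-random bound
\begin{equation}\label{eq:tight}
\int(1+r^2)\,d|\mu_t|(r)\leq C .
\end{equation}

\begin{lemma}\label{lem:avg}
Let $\Xi_t$ be random continuous functions on $\R$ with $\Xi_t(0)=0$ and
\[
|\Xi_t(r)-\Xi_t(r')|\leq C|r-r'|^{1/2}(1+|r|+|r'|)^{1/2}+Y_t\,(1+|r|+|r'|),
\]
where $Y_t\to0$ in $L^2$. Suppose that, for each $r$, $\Xi_t(r)$ converges weakly in $L^2$ to a constant $\xi(r)$. Then
\[
\lim_{t\to\infty}\E\int\Xi_t\,d\mu_t=\cT\big(A^*\xi(v)B\big).
\]
\end{lemma}

\begin{proof}
We have $\int e^{ikr}d\mu_t=\sum_{x\in\square}\big(A^*Z_t(k)e^{iks/t}Be^{-iks/t}\big)(x,x)$. If $g$ has an integrable Fourier transform, Lemma~\ref{lem:v} and dominated convergence give
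\[
\int g\,d\mu_t\longrightarrow\sum_{x\in\square}\big(A^*g(v)B\big)(x,x)\qquad\text{strongly in }L^2 .
\]
Let $r_i$ be a grid of mesh $\delta\leq1$ in $[-K,K]$, with $K\geq1$, and let $g_i$ be the corresponding tent functions. By \eqref{eq:tight}, replacing $\Xi_t$ by $\sum_i\Xi_t(r_i)g_i$ changes the expectation by at most $C(\sqrt{\delta K}+1/K)+o(1)$. Each term of this finite sum pairs a weakly convergent variable with a strongly convergent one. The sum therefore tends to $\cT\big(A^*\sum_i\xi(r_i)g_i(v)B\big)$. The function $\xi$ inherits the H\"older bound, and $v$ is bounded. Let $\delta\to0$ and then $K\to\infty$.
\end{proof}

To apply the lemma we use (M2) in the following form, valid for $t\geq1$:
\begin{equation}\label{eq:beta}
|\beta_t(r)-\beta_t(r')|\leq C|r-r'|^{1/2}+t^{-1/6}\,Y(1+|r|+|r'|)^{1/3}.
\end{equation}

\begin{thm}[Quantum diffusion]\label{thm:diff}
For every stationary composite and every real $\varphi\in C_c^\infty(\Delta)$,
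\[
\lim_{t\to\infty}\frac{\mathsf M_\varphi(t)}{t}=\frac1\pi\int\varphi^2\,d\fm .
\]
The limit is finite and at least $\frac{|\nu|}{\pi}\int\varphi^2\,dE$.
\end{thm}

\begin{proof}
For $x\in\square$, \eqref{eq:s} gives
\begin{equation}\label{eq:disp}
y-x=\sqrt t\,\beta_t\big(s(y)/t\big)+O\big(1+d(x)+d(y)\big).
\end{equation}
Take $A=B=\varphi(H)$, and note that $e^{-itH}\varphi(H)=U_t\varphi(H)$. By \eqref{eq:conf} and the triangle inequality,
\[
\mathsf M_\varphi(t)^{1/2}=\Big(t\,\E\int|\beta_t|^2\,d\mu_t\Big)^{1/2}+O(1).
\]
By \eqref{eq:beta} and (M3), Lemma~\ref{lem:avg} applies to $\Xi_t=|\beta_t|^2$, with $\xi(r)=2\alpha|r|$. The limit is $2\alpha\cT(\varphi(H)^2|v|)$, and the bounds follow from \eqref{eq:m}.
\end{proof}

The kernel of $[X_j,U_t]$ is $(y_j-x_j)(U_t-1)(y,x)$. Hence the same argument with $A=B=1$ gives
\begin{equation}\label{eq:XU}
\big\|[X_j,U_t]\big\|_2\leq C(1+|t|)^{1/2}.
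\end{equation}

\subsection{The conductivity tensor}

\begin{thm}[Half-integer plateau]\label{thm:cond}
For every stationary composite and every Fermi function $f$, the limit $\sigma=\lim_{\eta\searrow0}\sigma(\eta)$ exists, and
\[
\sigma_{12}=-\sigma_{21}=\frac{\nu_0+\nu_1}{4\pi},\qquad
\sigma_{11}=\sigma_{22}=\frac1{4\pi}\int(-f')\,d\fm .
\]
\end{thm}

\begin{proof}
\emph{Step 1: splitting.} Define
\[
K_\eta(a,b)=-\int_0^\infty e^{-\eta t}\,\cT\big((\partial_aH)(t)\,G_b\big)\,dt,\qquad\Sigma_\eta=Q+K_\eta .
\]
Insert \eqref{eq:split} into \eqref{eq:kubo}, and integrate by parts using $\cT(A(t)\,i[H,B])=-\frac d{dt}\cT(A(t)B)$. This gives
\[
\sigma_{jk}(\eta)=\Sigma_\eta(X_j,X_k)+\eta\int_0^\infty e^{-\eta t}\,\cT\big((\partial_{X_j}H)(t)\,B_{X_k}\big)\,dt .
\]
Since $\rho$ vanishes near the diagonal, $B_{X_k}=i[H,B']$ for a bounded covariant $B'$. A second integration by parts shows that the last term is $O(\eta)$.

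\emph{Step 2: change of coordinates.} Fix $\varepsilon\in(0,1)$. Let $\eta\leq\varepsilon$ and $\ell=\varepsilon/\eta$. Let $u$ be a component of $\Phi-X$, which is a bounded covariant function. As in \eqref{eq:stokes}, $Q(u,b)=-\cT(uG_b)$, and by antisymmetry $Q(a,u)=\cT(uG_a)$. The symbol that maps $\partial_bH$ to $G_b$ is symmetric, so $\cT((\partial_aH)(t)G_u)=\cT(G_a(t)\,i[H,u])$. Integrating by parts in $K_\eta$, we find that the boundary terms cancel $Q$:
\begin{equation}\label{eq:cob}
\Sigma_\eta(u,b)=-\cT(uG_b^-),\qquad\Sigma_\eta(a,u)=\cT(uG_a^+),\qquad
G_a^\pm=\eta\int_0^\infty e^{-\eta t}G_a(\pm t)\,dt .
\end{equation}
On $\square$, (M2) gives $|u|\leq C(1+Y)\sqrt\ell+d$. As $\chi(H)\in\cJ$, it follows that $\|\chi(H)u\|_2\leq C\sqrt\ell$. Together with \eqref{eq:XU} and $U_t-1=\chi(H)(U_t-1)\chi(H)$, this gives
\begin{equation}\label{eq:aU}
\big\|[a,U_t]\big\|_2\leq C\big(\sqrt{|t|}+\sqrt\ell\,\big)\qquad\text{for }a=X_j\text{ and for }a=\Phi_j .
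\end{equation}
By \eqref{eq:dd}, \eqref{eq:Hh} and \eqref{eq:heis},
\[
G_a^\pm=\pm f^{[1]}\bullet\Big(\eta^2\int_0^\infty e^{-\eta t}\,\psi\,U_{\pm t}^*[a,U_{\pm t}]\,\psi\,dt\Big).
\]
So $\|G_a^\pm\|_2\leq C\sqrt\eta$ for these $a$. Also $G_a^\pm=\chi(H)G_a^\pm\chi(H)$. Hence both traces in \eqref{eq:cob} are $O(\sqrt{\ell\eta})$, and
\begin{equation}\label{eq:step2}
\sigma_{jk}(\eta)=Q(\Phi_j,\Phi_k)+K_\eta(\Phi_j,\Phi_k)+O(\sqrt\varepsilon\,).
\end{equation}
Corollary~\ref{cor:Q} evaluates the first term on the right.

\emph{Step 3: the current in the wire.} Put $a=\Phi_j$ and $b=\Phi_k$. By \eqref{eq:Hh} and \eqref{eq:heis},
\begin{equation}\label{eq:K}
K_\eta(a,b)=-\int_0^\infty e^{-\tau}\,\cT\big(G_bU_t^*[a,U_t]\big)\Big|_{t=\tau/\eta}\,d\tau .
\end{equation}
Let $b'(x)=\bG_k'(s(x))$. Taylor's formula, \eqref{eq:s} and \eqref{eq:phi} show that $\ell(G_b-b'G_s)$ lies in $\cJ$, with constants independent of $\ell$. In particular $\|G_b\|_2\leq C\ell^{-1/2}$, by (M2). By \eqref{eq:aU}, the trace in \eqref{eq:K} is at most $C(1+\sqrt{\tau/\varepsilon})$ in modulus. We may therefore let $\eta\to0$ under the integral.

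Fix $\tau>0$, so that $\kappa=\ell/t=\varepsilon/\tau$ is fixed as $\eta\to0$. By \eqref{eq:aU}, replacing $G_b$ by $b'G_s$ costs $o(1)$. The trace then becomes
\[
\E\sum_{x\in\square}\sum_y\bG_k'(0)\,\overline{(U_tG_s)(y,x)}\,\big(a(y)-a(x)\big)\,U_t(y,x).
\]
By \eqref{eq:phi} and \eqref{eq:conf}, replacing $a$ by $\bG_j\circ s$ costs $O(1/\ell)$. What remains is $\E\int\Xi_t\,d\mu_t$, with $A=G_s$, $B=1$ and
\[
\Xi_t(r)=\bG_k'(0)\big(\bG_j(tr)-\bG_j(0)\big)
=\frac{\beta_t^k(\kappa/2)-\beta_t^k(-\kappa/2)}{\kappa^2}\int_{-\kappa/2}^{\kappa/2}\big(\beta_t^j(r+r')-\beta_t^j(r')\big)\,dr' .
\]
By \eqref{eq:beta} and (M3), Lemma~\ref{lem:avg} applies with
\[
\xi(r)=\alpha\,\delta_{jk}\,\theta(r/\kappa),\qquad
\theta(r)=\int_{-1/2}^{1/2}dr'\int_{r'}^{r'+r}\one_{[-1/2,1/2]}(r'')\,dr'' .
\]
The function $\theta$ is bounded, $\theta(0)=0$, and $\theta(r)=\frac12\sgn r$ for $|r|\geq1$. Hence
\[
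\lim_{\varepsilon\to0}\lim_{\eta\to0}K_\eta(\Phi_j,\Phi_k)
=-\alpha\delta_{jk}\lim_{\varepsilon\to0}\int_0^\infty e^{-\tau}\,\cT\big(G_s\,\theta(\tau v/\varepsilon)\big)\,d\tau
=-\frac\alpha2\,\delta_{jk}\,\cT(G_s\sgn v).
\]
By the chain rule and \eqref{eq:mt}, $\cT(G_s\sgn v)=\cT(f'(H)|v|)$. The theorem now follows from \eqref{eq:step2}, Corollary~\ref{cor:Q} and the antisymmetry of $Q$.
\end{proof}

\subsection{The regime of independent disorder}

It remains to determine $\fm$. The velocity $v$ is the same in the past and in the future, so almost surely no wave is reflected. We show that independent disorder then forbids counter-propagating waves. The argument is in the spirit of Kotani theory \cite{Kot}. The purity statement uses the mechanism of Jak\v si\'c and Last \cite{JL}.

\begin{thm}[Universal values]\label{thm:and}
Let $H$ be a stationary composite of Anderson type. Then, almost surely, its spectrum in $\Delta$ is purely absolutely continuous. Moreover $d\fm=|\nu|\,dE$, so that \eqref{eq:intro} holds.
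\end{thm}

\begin{proof}
Write $g(x,y;z)=\langle\delta_x,(H-z)^{-1}\delta_y\rangle$. We first show that, almost surely,
\begin{equation}\label{eq:nz}
g(x,y;E+i0)\neq0\qquad\text{for all $x,y$ and almost every $E$}.
\end{equation}
Let $x=x_0,\dots,x_n=y$ be a shortest path in the hopping graph. The entry $H^{2n+1}(x,y)$ is a polynomial in finitely many diagonal entries. The coefficient of $V_{x_0}\cdots V_{x_n}$ is $\prod_iH(x_{i-1},x_i)\neq0$. So this entry is almost surely non-zero, and $g(x,y;\cdot)$ does not vanish identically in the upper half-plane. The Luzin--Privalov uniqueness theorem gives \eqref{eq:nz}.

Resample one entry $V_x$ to obtain $H'=H+\lambda|\delta_x\rangle\langle\delta_x|$. The triple $(\cL,\Gamma,H')$ has the same law as $(\cL,\Gamma,H)$, and given the latter, $\lambda$ has a density. Primes will refer to $H'$. Represent the absolutely continuous part of $H$ as a direct integral over $E$, and write $\delta_y(E)$ for the fibres of $\delta_y$. They span a dense subspace of almost every fibre.

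We use the scattering theory of rank one perturbations \cite[Ch.~X, \S4]{Kato}. The wave operators $W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH'}e^{-itH}P_{\rm ac}(H)$ exist. They are unitary between the absolutely continuous subspaces, and they intertwine $H$ and $H'$. Taking Abel limits in Duhamel's formula for $e^{itH}e^{-itH'}\delta_y$ gives, for almost every $E$,
\begin{equation}\label{eq:wave}
(W_\pm^*\delta_y)(E)=\delta_y(E)-\lambda\,g'(x,y;E\pm i0)\,\delta_x(E),\qquad
g'(x,y;z)=\frac{g(x,y;z)}{1+\lambda g(x,x;z)}.
\end{equation}

\emph{Purity.} Let $S_x$ be the set of $E$ at which $g(x,x;E+i0)$ exists, is finite and has positive imaginary part. It does not depend on $V_x$, and it equals $\{E:\delta_x(E)\neq0\}$ up to a null set. Given $H$, for almost every $E\in S_x$ the vector $(W_+^*\delta_y)(E)$ in \eqref{eq:wave} vanishes for at most one $\lambda$, by \eqref{eq:nz}. By Fubini's theorem, almost surely $S_x'\subset S_y'$ up to a null set. Thus all the sets $S_y$ agree up to null sets, almost surely.

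By Theorem~\ref{thm:ac}, each $\Delta\setminus S_y$ is then a null set. The singular part of the spectral measure of $\delta_y$ gives no mass to $S_y$. By spectral averaging \cite{SW}, a null set that does not depend on $V_y$ has zero mass for almost every $V_y$. Hence there is no singular spectrum in $\Delta$.

\emph{The velocity is a function of the energy.} We restrict all operators to energies in $\Delta'$. By Lemma~\ref{lem:v} there is a sequence $t_n\to\infty$ such that, almost surely, $U_t^*e^{iks/t}U_t\to e^{ikv}$ strongly along $t=\pm t_n$, for all rational $k$. The same holds for $H'$, with the same function $s$. Since $\|e^{-itH'}W_\pm\phi-e^{-itH}\phi\|\to0$ as $t\to\pm\infty$, we get $W_\pm^*e^{ikv'}W_\pm=e^{ikv}$. Therefore
\[
vW_\pm^*=W_\pm^*v' .
\]
In particular, $v$ commutes with the scattering operator $\mathsf S=W_+^*W_-$. Both operators act fibre by fibre. By \eqref{eq:wave}, the fibres of $(\mathsf S-1)W_-^*\delta_y=(W_+^*-W_-^*)\delta_y$ are multiples of $\delta_x(E)$, and for $y=x$ the multiple is non-zero almost everywhere. So $\mathsf S(E)-1$ has range $\C\delta_x(E)$. It follows that $\delta_x(E)$ is an eigenvector of $v(E)$.

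This conclusion holds almost surely for every site, and also for $H'$. Thus, for almost every $E$, the three non-zero vectors
\[
\delta_x(E),\qquad\delta_y(E),\qquad\delta_y(E)-\lambda g'(x,y;E+i0)\,\delta_x(E)
\]
are eigenvectors of $v(E)$. The coefficient in the third is non-zero by \eqref{eq:nz}, so the first two have the same eigenvalue. Hence $v(E)$ is a scalar.

\emph{The sign of the velocity.} The covariant projection $Z=\one_{\Delta'}(H)\one(\nu v<0)$ is now of the form $\one_S(H)$, for a set $S\subset\Delta'$ that may depend on the sample. By \eqref{eq:flux} and \eqref{eq:mt}, $\nu\,\cT(Zv)\geq0$. By the definition of $Z$, this forces $Z=0$. So $|v|=v\sgn\nu$ at energies in $\Delta'$, and \eqref{eq:m} gives $d\fm=|\nu|\,dE$.
\end{proof}

\section{Discussion and conclusions}

The phase described here is not an integer Hall insulator. Its direct conductivity is finite and non-zero, and its Hall conductivity is a half-integer whenever $\nu$ is odd. It occupies an interval of energies and, by Remark~\ref{rem:stab}, an open set of Hamiltonians. Thus the mobility gap hypothesis of \cite{BES,BP} cannot be replaced by ergodicity and independent disorder, even at almost every Fermi level. For the same reason, any proof that plateau transitions are sharp must use more about the background than its ergodicity.

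The two insulators need not occupy much of the sample. The fraction of the plane at distance greater than $R$ from $\Gamma$ tends to zero as $R\to\infty$, and elsewhere $H$ is unrestricted. Hence any stationary Hamiltonian on the same pattern, however strongly localized, becomes such a metal after a stationary modification on a set of arbitrarily small density.

The results have limits. The medium contains arbitrarily wide insulating corridors, so its hull is not minimal. The conductivity is averaged over the Fermi level before $\eta\to0$, and we give no rate of convergence. Theorem~\ref{thm:diff} concerns the second moment averaged over the medium, and we do not assert a Gaussian limit. It would be interesting to know whether a stable Hall metal exists on a repetitive pattern.

\appendix
\section{Appendix: Geometry of the folded medium}

Here we prove Proposition~\ref{prop:med}. We use $L_n\geq w_n$ and $\sum_{k\leq n}w_k\leq Cw_n$.

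\subsection{Separation}

Let $g(r)=c\min\{r,r^{1/32}\}$. Since $|\Gamma_n|\leq C2^n$, we can choose $c\leq1/\sqrt2$ such that $g(|\Gamma_{n+1}|)\leq w_n$ for all $n$. We prove by induction that points of $\Gamma_n$ at arc distance $r$ are at least $g(r)$ apart. This is clear for $n=0$.

First pass from $\Gamma_n$ to $\Gamma_n^+$. A lead runs along the outward extension of an angle bisector of $T_n$. Moving a distance $a$ along it, starting from the vertex, increases the distance to every point of $T_n$ by at least $a/\sqrt2$. As $g$ is $c$-Lipschitz, the bound extends to one point on a lead and one on $\Gamma_n$. It is clear for two points on the same lead. Points on different leads are at least $L_n\geq w_n$ apart.

Now take points $x,y$ in the first and second halves of $\Gamma_{n+1}$. Use coordinates centred at $\mathsf O$, with $\mathsf A$ on the negative horizontal axis and $\mathsf C$ on the positive vertical axis. Then $y_1\geq0$. If $x$ is not on the lead ending at $\mathsf O$, then $x_1\leq-w_n$. If it is, then $x_1\leq0$ and $x_2\leq w_n$, and there are three cases:
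\begin{itemize}
\item $y$ lies in the inner triangle, and then $y_1\geq w_n$;
\item $y$ lies on the lead to $\mathsf C$, and then $y_2\geq w_n+L_n$;
\item $y$ lies on the other lead at $\mathsf O$, which is perpendicular to the first.
\end{itemize}
In every case $|x-y|\geq\min\{w_n,r/\sqrt2\}\geq g(r)$. This proves \eqref{eq:sep}.

\subsection{The ideal curve}

Each marked triangle has an ideal curve $\gamma$, defined on $[0,1]$ and running from $\mathsf A$ to $\mathsf C$. It consists of the ideal curve of the first half, followed by that of the second half run backwards, each at double speed. This rule is a contraction, so it defines $\gamma$. Dyadic intervals of length $2^{-k}$ are mapped onto the triangles of the $k$-th subdivision. Writing $\gamma_n$ for the ideal curve of $T_n$, we have
\begin{equation}\label{eq:ideal}
|\gamma_n(\tau)-\gamma_n(\tau')|\leq CL_n|\tau-\tau'|^{1/2},\qquad
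\big|\Gamma_n(\tau|\Gamma_n|)-\gamma_n(\tau)\big|\leq Cw_n .
\end{equation}
The second bound follows by induction. Passing from $T_n$ to $T_n^+$ changes positions and arc length parameters by $O(w_n)$, and passing to $T_{n+1}$ adds no error. The same induction shows that the $i$-th tile of level $j$ along $\Gamma_n$, for $0\leq i<2^{n-j}$, occupies parameters within $Cw_n$ of $2^{j-n}|\Gamma_n|\,[i,i+1]$. Since $\gamma_n$ is onto, every point of $T_n$ is within $Cw_n$ of $\Gamma_n$.

Extend $\gamma=\gamma_n$ by constants to $\R$, and let $\hat\gamma(\xi)=\int e^{i\xi\tau}d\gamma(\tau)\in\C^2$. Let $\zeta$ be the integral over $[0,\frac12]$. By similarity, $|\zeta|^2=\frac12|\hat\gamma(\xi/2)|^2$. By the quarter turn, $\hat\gamma(\xi)=\zeta\pm e^{i\xi}J\bar\zeta$. These two terms are orthogonal, because $J$ is antisymmetric. Hence
\[
|\hat\gamma(\xi)|=|\hat\gamma(\xi/2)|=\dots=|\hat\gamma(0)|=L_n .
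\]
This is the classical Golay--Rudin--Shapiro identity, in the form appropriate to folded curves \cite{MFT}. Consider the matrix
\[
\mathsf K(r,r')=\int_\R\big(\gamma(\tau+r)-\gamma(\tau)\big)\big(\gamma(\tau+r')-\gamma(\tau)\big)^{\mathsf t}\,d\tau .
\]
Plancherel's theorem gives $\operatorname{tr}\mathsf K(r,r')=\frac12L_n^2(|r|+|r'|-|r-r'|)$. Since $\hat\gamma(-\xi)=\overline{\hat\gamma(\xi)}$, it also gives $\mathsf K(-r,-r')=\mathsf K(r,r')^{\mathsf t}$. Every $2\times2$ matrix satisfies $\mathsf K+J\mathsf K^{\mathsf t}J^{-1}=(\operatorname{tr}\mathsf K)\,1$. Averaging over the four types therefore gives
\begin{equation}\label{eq:cov}
\frac14\sum_{a\in\Z/4}J^a\,\mathsf K\big((-1)^ar,(-1)^ar'\big)J^{-a}=\frac{L_n^2}{4}\big(|r|+|r'|-|r-r'|\big)\,1 .
\end{equation}

\subsection{Statistical properties}

Let $\Theta_n(b)$ be the event that the origin lies in a tile of level $n$, at distance greater than $b$ from its boundary. Then
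\begin{equation}\label{eq:bad}
1-\mathbb P\big(\Theta_n(b)\big)\leq C(w_n+b)\,2^{-n/2}.
\end{equation}
So the tiles almost surely exhaust the plane, and $\Gamma$ is infinite in both directions. Translating $z_n$ inside a tile preserves the measure, so by \eqref{eq:bad} the law is invariant under $\R^2$. The map $(a_n,z_n)\mapsto(a_n+1,Jz_n)$ preserves the measure, and it rotates and reverses $\Gamma$. Tiles of level $n$ have density $2^{1-n}L_\infty^{-2}$, and the length of their arcs per unit area increases to $1/\alpha$. This proves (M1).

Let $\mathcal F_k$ be the $\sigma$-field generated by $\Theta_k$ and, on that event, by $(a_k,z_k)$. These $\sigma$-fields increase and generate everything. Condition on an event $\mathcal E\in\mathcal F_k$ with $\mathcal E\subset\Theta_k$. Then $(a_j)_{j\geq k}$ is a lazy random walk on $\Z/4$, whose non-trivial Fourier coefficients are at most $2^{-(j-k)/2}$ in modulus. Thus
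\begin{equation}\label{eq:mix}
\text{given $\mathcal E$, the law of $(a_j,b_j,b_{j+1},\dots)$ is uniform up to $o(1)$ in total variation, as $j\to\infty$.}
\end{equation}
On $\Theta_j$, a translation invariant event depends only on $(a_j,b_j,b_{j+1},\dots)$. By \eqref{eq:mix} it is independent of every $\mathcal E$, so the action of $\R^2$ is ergodic.

The margins $T_n^+\setminus T_n$ contain arbitrarily large discs that miss $\Gamma$, so at least one side of $\Gamma$ contains such discs. By ergodicity and the symmetry exchanging the sides, both sides do. Hence $\Gamma$ is an interface.

To prove (M2), let $b\geq1$ and choose $n$ with $2^n\asymp b^8$, so that $w_n\asymp b^{1/4}$. Let $\mathcal G_b=\Theta_n(C'b)$ with $C'$ a large constant. By \eqref{eq:bad}, its complement has probability $O(b^{-3})$. On $\mathcal G_b$ the arc $\Gamma([-b,b])$ lies in the tile of level $n$ that contains the origin. By \eqref{eq:ideal}, for $|r|,|r'|\leq b$,
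\[
|\Gamma(r)-\Gamma(r')|\leq C|r-r'|^{1/2}+Y_b,\qquad Y_b=Cb^{1/4}+2b\,\one_{\mathcal G_b^c}.
\]
The $L^4$ norm of $Y_b$ is $O(b^{1/4})$. So (M2) holds with $Y=2\sum_{k\geq0}2^{-k/3}Y_{2^k}$.

To prove (M3), fix $r$ and $r'$. The products in question are bounded in $L^2$ by (M2). It therefore suffices to compute their expectations given an event $\mathcal E\subset\Theta_k$ as above. Take $b=t(1+|r|+|r'|)$, take $n$ as before, and choose $j$ with $2^j\asymp\sqrt t$. The event $\mathcal G_b^c$ contributes $o(1)$.

Let $i$ be the index along $\Gamma_n$ of the tile of level $j$ that contains the origin. Let $\tau$ be uniformly distributed in $2^{j-n}[i,i+1]$, using auxiliary randomness. The point $\Gamma(0)$ is at bounded distance from the arc of level $k$ around the origin, hence at bounded arc distance from it, by \eqref{eq:sep}. So on $\mathcal G_b$ its parameter in $\Gamma_n$ is $\tau|\Gamma_n|+O(\sqrt t)$. With $a=a_n$, \eqref{eq:ideal} gives
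\[
\beta_t(r)=t^{-1/2}J^a\Big(\gamma_n\big(\tau+(-1)^atr/|\Gamma_n|\big)-\gamma_n(\tau)\Big)+O(t^{-1/4}),
\]
and likewise for $r'$. The main terms are uniformly bounded.

The pair $(a_n,i)$ is a bijective function of $(a_j,b_j,\dots,b_{n-1})$. By \eqref{eq:mix}, $(a,\tau)$ is asymptotically uniform on $\Z/4\times[0,1]$. Extending the integral in $\tau$ to $\R$ costs $O(t/|\Gamma_n|)=o(1)$. By \eqref{eq:cov},
\[
\E\big[\beta_t(r)\beta_t(r')^{\mathsf t}\,\big|\,\mathcal E\big]=\frac{L_n^2}{4|\Gamma_n|}\big(|r|+|r'|-|r-r'|\big)\,1+o(1),
\]
which is (M3).

All these properties are preserved by dilation, with $\alpha$ multiplied by the dilation factor. An ergodic action of $\R^2$ has countably many eigenvalues, and a lattice acts ergodically unless its dual lattice contains a non-zero eigenvalue. This excludes only countably many dilations, and the proof of Proposition~\ref{prop:med} is complete.

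\end{document}
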